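\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\df}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\newcommand{\head}[1]{\medskip\noindent\textbf{\textsc{#1. }}}
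\newcommand{\step}[1]{\smallskip\noindent\textbf{#1 }}

\begin{document}

\title[Thin films in partial wetting]{Thin films with Navier slip in partial wetting: global solutions in two dimensions and weak--strong uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the thin-film equation with Navier slip and a prescribed non-zero contact angle on a two-dimensional substrate. For every non-negative initial value in $H^1$ we construct a global weak solution. At almost every time it is continuous, its flux is given by the lubrication law on the wetted set, and its contact angle does not exceed Young's angle outside a countable set. Young's law holds in variational form up to an error controlled by an energy defect. We then prove that every such weak solution coincides with a classical solution, with the natural logarithmic expansion at the moving contact line, for as long as the latter exists. The construction uses the minimising-movement scheme with frozen mobility and singular potential of Gladbach, Jansen and Lienstromberg, together with a one-sided estimate for the pressure. Uniqueness follows from a relative energy which contains the entropy $u\log u$ weighted by the speed of the contact line.
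\end{abstract}

\maketitle

\section{Introduction}

We study the fourth-order free-boundary problem
\begin{equation}\label{eq:PDE}
\begin{cases}
\partial_t u+\dv j=0,\quad j=m(u)(\nabla\Delta u+\gamma) &\text{in }\{u>0\},\\
|\nabla u|=1,\quad V=\lim\, (j\cdot n)/u &\text{on }\partial\{u(t)>0\},\\
u(0)=u_0
\end{cases}
\end{equation}
on the torus $\T=\R^2/(L\mathbb Z)^2$. The unknown $u\ge0$ is the height of a viscous droplet on a solid plane. The boundary of the wetted set $\{u(t)>0\}$ is the contact line, with outer normal $n$ and normal velocity $V$. The two conditions on it say that the droplet meets the solid at Young's angle, scaled to one, and that the contact line moves with the liquid.

Weak solutions with a non-zero contact angle were first constructed by Otto \cite{Otto}, in one dimension. To our knowledge two basic questions have remained open since then. Are there global weak solutions on a two-dimensional substrate? And can a solution with only the regularity provided by the energy depart from a classical solution whose contact line moves? We address both questions for one and the same notion of solution.

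\subsection{Physical background and assumptions}

Problem \eqref{eq:PDE} is the lubrication model for a partially wetting liquid \cite{deGennes}. Throughout, the mobility is
\[
m(y)=y^2+\kappa y^3,\qquad \kappa\ge0 .
\]
After rescaling, $\kappa>0$ is the mobility given by the Navier-slip condition, and $\kappa=0$ is its slip-dominated limit. The constant vector $\gamma\in\R^2$, which may be zero, is the component of gravity along the substrate. The energy
\[
E[u]=\tfrac12\int|\nabla u|^2+\tfrac12|\{u>0\}|
\]
charges both the area of the free surface and the wetted area. With the pressure $p=-\Delta u$, regular solutions conserve mass and satisfy
\[
\frac{\mathrm d}{\mathrm dt}E[u]=\int_{\{u>0\}} j\cdot\nabla p=-\int_{\{u>0\}}\Bigl(\frac{|j|^2}{m(u)}-\gamma\cdot j\Bigr).
\]

\subsection{Main results}

We show the following.
\begin{itemize}
\item Every $u_0\in H^1(\T)$ with $u_0\ge0$ gives rise to a global weak solution (Theorem \ref{thm:existence}). Nothing is assumed about the initial wetted set.
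\item Weak solutions are stable with respect to classical ones, and equal to them if the initial values agree (Theorem \ref{thm:ws}). The contact line may advance or recede, and no smallness is required.
\item Positive precursor-film approximations converge to the classical solution on its whole interval of existence (Corollary \ref{cor:conv}).
\end{itemize}

\head{Existence}
Since $m$ is superlinear, the transport distance associated with \eqref{eq:PDE} degenerates \cite[Appendix A]{GJL}. The idea of Gladbach, Jansen and Lienstromberg \cite{GJL} is to do without a distance. One minimises over pairs of a height and a flux with the mobility frozen, keeps the height positive by a singular potential, and identifies the limit flux only on the set where the limit is positive. Their last step rests on the embedding of $H^1$ into the continuous functions and is therefore one-dimensional. We replace this embedding by the estimate
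\[
\int p_-^2|\nabla u|^2\lesssim 1+\int m(u)|\nabla p|^2 ,
\]
which is uniform in the approximation. Through the Aleksandrov--Bakelman--Pucci argument it yields a minimum principle, and this prevents the approximate films from developing tiny holes.

\head{Weak--strong uniqueness}
Here too we compare fluxes rather than measuring a distance. The weak solution is allowed to have infinitely many components, a contact line of infinite length and an energy defect.

\head{What is not proved}
We do not show that the energy defect in Definition \ref{def:weak} vanishes when no classical solution exists. Nor do we construct classical solutions for general data: as usual in a weak--strong uniqueness theorem, their existence is a hypothesis. Appendix \ref{app} provides examples with moving contact lines.

\subsection{Formal derivation of the weak formulation and the relative energy}

For a vector field $B$ we always write
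\[
q=\dv B,\qquad M=-qI-\nabla B-\nabla B^{T}.
\]
The derivative of $E$ along the flow $\partial_tu+\dv(uB)=0$ is
\[
\delta E[u](B)=\int\tfrac12\nabla u\cdot M\nabla u+\tfrac12 q\one_{\{u>0\}}-u\nabla u\cdot\nabla q .
\]
Set
\[
Y[u](B)=\delta E[u](B)+\int_{\{u>0\}}u\,\nabla\Delta u\cdot B .
\]
If $u$ is regular up to a regular contact line, integration by parts gives
\[
Y[u](B)=\tfrac12\int_{\partial\{u>0\}}(1-|\nabla u|^2)\,B\cdot n\dd\mathcal H^1 .
\]
Thus $Y[u]=0$ is a form of Young's law that makes sense whenever energy and dissipation are finite.

Let $v$ be a classical solution. The obvious relative energy subtracts from $E[u]$ the integral of $u$ against the pressure of $v$. At a contact line which moves inwards with speed $A$, this pressure has the form $g_0-A\log v$ with $g_0$ bounded. Its gradient is not integrable against a flux that lives on the wetted set of $u$. We therefore evaluate the logarithm at $u$ and use $g_0-A\log u$ as the comparison pressure. This leads to the functional
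\[
E[u]+\int A(u\log u-u)-g_0u .
\]
Its middle term is concave where $A<0$. The functional is nevertheless coercive around $v$, because the logarithm in this term cancels the logarithm in $|\nabla v|^2-1$ up to a divergence.

\subsection{Related results}

\head{Weak solutions}
For zero contact angle the theory goes back to \cite{BF,BBD}, and higher dimensions are covered by \cite{DGG,Gruen}. The higher-dimensional results use entropy estimates that are incompatible with a non-zero angle. For non-zero angle, Otto \cite{Otto} treats $m(y)=y$ by means of the Wasserstein distance. Other mobilities are considered by Bertsch, Giacomelli and Karali \cite{BGK} and by Mellet \cite{Mellet}, who obtain the contact-angle condition in weaker senses. These three works are one-dimensional. We borrow from \cite{BGK,Mellet} the approximation of the wetted area by a smooth potential.

\head{Classical solutions and uniqueness}
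Kn\"upfer \cite{K11,K15} proves well-posedness in one dimension for non-zero angle. Degtyarev \cite{Deg} obtains local classical solutions in higher dimensions for $m(y)=y^2$, in weighted H\"older spaces; Definition \ref{def:classical} asks for more regularity than these spaces encode. The uniqueness statements in these works concern classical solutions. The results of John \cite{John} for zero angle, and the recent one-dimensional results of Taranets and Chugunova \cite{TC}, also rest on assumptions about the regularity or the contact-point behaviour of the solutions being compared. In Theorem \ref{thm:ws} only one of the two solutions is regular.

\head{Relative energies}
The combination of a relative interfacial energy with a weighted bulk error follows Fischer and Hensel \cite{FH}; see \cite{KL} for a fourth-order geometric flow. Our way of including an energy defect in a variational inequality is that of energy-variational solutions \cite{ELS}. Identifying a limit along subsequences that depend on time is a device used by R\"oger \cite{Roeger}.

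\subsection{Outline}

Section \ref{sec:mms} constructs positive solutions to a modified equation. In Section \ref{sec:limit} we remove the modification. Section \ref{sec:ws} contains the proof of weak--strong uniqueness and uses nothing from the earlier sections except Definition \ref{def:weak}. Appendix \ref{app} constructs sliding ridges.

\subsection{Notation}

Integrals without a domain are taken over $\T$, and $\|\cdot\|_r$ is the norm of $L^r(\T)$. Matrices carry the operator norm. We write $y_\pm=\max\{\pm y,0\}$, $\xi^\perp=(-\xi_2,\xi_1)$, and $\BB_\rho(x)$ for a disc of small radius $\rho$. We often use the two-dimensional embeddings $W^{1,1}\subset L^2$ and $H^1\subset L^r$, $r<\infty$.

\section{Minimising movements for a modified equation}\label{sec:mms}

For $\sigma\in(0,1)$ let $m_\sigma=m+\sigma^2$ and
\[
G_\sigma=W_\sigma+\sigma^2S,\qquad W_\sigma(y)=\frac{y^2}{2(y^2+\sigma^2)},\qquad S(y)=y-1-\log y,
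\]
with $S=+\infty$ on $(-\infty,0]$. The modified energy is $E^\sigma[u]=\int\frac12|\nabla u|^2+G_\sigma(u)$. For $y\ge0$ we have
\begin{equation}\label{eq:W}
0\le yW_\sigma'(y)\le 2W_\sigma(y)\le1,\qquad \frac{y^2}{m_\sigma(y)}\le2W_\sigma(y).
\end{equation}
Fix $u_0\in H^1(\T)$ with $u_0\ge0$. We may assume $u_0\not\equiv0$. The functions $u_0^\sigma=\min\{u_0,1/\sigma\}+\sigma^2$ converge to $u_0$ in $H^1$, and $E^\sigma[u_0^\sigma]\to E[u_0]$.

For $\delta\in(0,1)$ let $S_\delta$ be equal to $S$ on $[\delta,\infty)$, and to the second-order Taylor polynomial of $S$ at $\delta$ elsewhere. Put $S_0=S$. These functions are convex, and $0\le S_\delta\le S$, $S_\delta'\le1$ and $yS_\delta'(y)\ge-1$.

\begin{lemma}\label{lem:pressure}
Let $u\in H^2(\T)$ have positive mass, and let $p=-\Delta u+W_\sigma'(u)+\sigma^2S_\delta'(u)$ belong to $H^1(\T)$. If $\delta=0$, assume that $u>0$ almost everywhere. Then
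\begin{equation}\label{eq:pH1}
\|p\|_{H^1}\le C(\sigma^{-1}+\|\nabla p\|_2).
\end{equation}
If $\delta>0$, then also
\begin{equation}\label{eq:W24}
\|u\|_{W^{2,4}}+\|S_\delta'(u)\|_4\le C_\sigma(1+\|\nabla p\|_2).
\end{equation}
The constants depend on $u$ only through a lower bound for its mass and an upper bound for $\|u\|_2$, and they do not depend on $\delta$.
\end{lemma}

\begin{proof}
The mean $\bar p$ of $p$ is at most $\sup W_\sigma'+1\le C/\sigma$. Testing with $u$ gives $\int pu\ge-|\T|$, so that $\bar p\int u\ge-|\T|-C\|\nabla p\|_2\|u\|_2$. This proves \eqref{eq:pH1}. Testing with $S_\delta'(u)^3$ and using convexity gives $\sigma^2\|S_\delta'(u)\|_4\le\|p-W_\sigma'(u)\|_4$. Elliptic regularity then yields \eqref{eq:W24}.
\end{proof}

\subsection{A single time step}

Let $h>0$, and let $u^*$ be bounded with $E^\sigma[u^*]<\infty$. As in \cite{GJL}, we minimise
\[
\mathcal F[u,j]=E^\sigma[u]+h\int\Bigl(\frac{|j|^2}{2m_\sigma(u^*)}-\gamma\cdot j\Bigr)
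\]
among all $(u,j)\in H^1\times L^2$ with $u-u^*+h\dv j=0$.

\begin{proposition}\label{prop:step}
There is a minimiser $(u,j)$ such that $u>0$ almost everywhere, the pressure $p=-\Delta u+G_\sigma'(u)$ belongs to $H^1$, the estimate \eqref{eq:W24} holds with $\delta=0$, and $j=m_\sigma(u^*)(\gamma-\nabla p)$. Moreover,
\begin{equation}\label{eq:step}
E^\sigma[u]+h\int\Bigl(\frac{|j|^2}{m_\sigma(u^*)}-\gamma\cdot j\Bigr)\le E^\sigma[u^*]+C_\sigma h^2\|j\|_1^2 .
\end{equation}
\end{proposition}

\begin{proof}
\step{(i) Existence and Euler--Lagrange equation.}
Replace $S$ by $S_\delta$. The direct method gives minimisers $(u_\delta,j_\delta)$, and comparison with $(u^*,0)$ bounds them in $H^1\times L^2$. Variations in the direction $(-h\dv k,k)$, with $k$ smooth, show that the corresponding pressure satisfies $\nabla p_\delta=\gamma-j_\delta/m_\sigma(u^*)$. Hence $p_\delta\in H^1$, $u_\delta\in H^2$, and Lemma \ref{lem:pressure} applies.

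Along a sequence $\delta\to0$ we obtain $u_\delta\rightharpoonup u$ in $W^{2,4}$, $p_\delta\rightharpoonup p$ in $H^1$ and $j_\delta\rightharpoonup j$ in $L^2$. By \eqref{eq:W24} and Fatou's lemma, $u>0$ almost everywhere. Thus $S_\delta'(u_\delta)\to S'(u)$ almost everywhere and weakly in $L^4$, and the equations and bounds pass to the limit. Since $S_\delta\le S$, lower semicontinuity shows that $(u,j)$ minimises $\mathcal F$.

\step{(ii) Energy inequality.}
As $G_\sigma''$ is bounded below,
\[
E^\sigma[u^*]\ge E^\sigma[u]+\int p(u^*-u)+\tfrac12\|\nabla(u-u^*)\|_2^2-C_\sigma\|u-u^*\|_2^2 .
\]
The integral equals $-h\int j\cdot\nabla p$. By interpolation, the last two terms together are at least $-C_\sigma\|u-u^*\|_{H^{-3}}^2\ge-C_\sigma h^2\|j\|_1^2$.
\end{proof}

\subsection{The limit of vanishing step size}

\begin{theorem}\label{thm:mod}
There are $u^\sigma\in C([0,\infty);L^2)$ with $u^\sigma(0)=u_0^\sigma$ and a vector field $w^\sigma$ with the following properties.
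\begin{enumerate}[label=(\roman*)]
\item The flux $j^\sigma=\sqrt{m_\sigma(u^\sigma)}\,w^\sigma$ satisfies $\partial_tu^\sigma+\dv j^\sigma=0$.
\item At almost every time we have $u^\sigma\in W^{2,4}$, $u^\sigma>0$ almost everywhere, $1/u^\sigma\in L^4$, and
\[
p^\sigma:=-\Delta u^\sigma+G_\sigma'(u^\sigma)\in H^1,\qquad w^\sigma=\sqrt{m_\sigma(u^\sigma)}\,(\gamma-\nabla p^\sigma).
\]
\item For all $t$ we have $E^\sigma[u^\sigma(t)]+\int_0^t\!\int(|w^\sigma|^2-\gamma\cdot j^\sigma)\le E^\sigma[u_0^\sigma]$.
\item For each $T$, the quantities $\sup_{t\le T}E^\sigma[u^\sigma(t)]$, $\|w^\sigma\|_{L^2((0,T)\times\T)}$ and $\|u^\sigma\|_{C^{1/2}([0,T];H^{-3})}$ are bounded independently of $\sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
The minimiser in Proposition \ref{prop:step} is bounded, so the step can be iterated starting from $u_0^\sigma$. Denote the iterates by $(u_k,j_k,p_k)$ and put $w_k=j_k/\sqrt{m_\sigma(u_{k-1})}$. Mass is conserved, and the inequality $\|u\|_3^3\le C\|u\|_{H^1}^2\|u\|_1$ gives $\int m_\sigma(u_k)\le C(1+E^\sigma[u_k])$. Comparison with $(u_{k-1},0)$ therefore yields
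\[
E^\sigma[u_k]+\tfrac h4\|w_k\|_2^2\le E^\sigma[u_{k-1}]+Ch\bigl(1+E^\sigma[u_{k-1}]\bigr).
\]
On $[0,T]$ this bounds the energies and $\sum h\|w_k\|_2^2$, uniformly in $h$ and $\sigma$. Since $\|j_k\|_1\le C\|w_k\|_2$, the piecewise constant interpolation satisfies $\|u_h(t)-u_h(t')\|_{H^{-3}}\le C(|t-t'|+h)^{1/2}$.

By the Arzel\`a--Ascoli theorem and interpolation, along a sequence $h\to0$ both $u_h$ and $u_h(\cdot-h)$ converge to a limit $u^\sigma$ in $L^r(\T)$, for every $r<\infty$ and locally uniformly in time. By \eqref{eq:pH1} and \eqref{eq:W24} we may also assume that $w_h$, $p_h$, $u_h$ and $S'(u_h)$ converge weakly in $L^2(0,T;X)$, with $X=L^2$, $H^1$, $W^{2,4}$ and $L^4$ respectively. The last limit is $S'(u^\sigma)$, as in the previous proof. This gives (i), (ii) and (iv). The error terms in \eqref{eq:step} add up to at most $C_\sigma h$, so (iii) follows by lower semicontinuity.
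\end{proof}

\section{The limit $\sigma\to0$: weak solutions with non-zero contact angle}\label{sec:limit}

\begin{definition}\label{def:weak}
A non-negative function $u\in L^\infty_{\rm loc}([0,\infty);H^1)\cap C([0,\infty);L^2)$ with $u(0)=u_0$ is a \emph{weak solution} to \eqref{eq:PDE} if the following conditions hold.
\begin{enumerate}[label=(W\arabic*)]
\item For almost every $t$, the function $u(t)$ is continuous and belongs to $H^3_{\rm loc}(\{u(t)>0\})$. The field $w=\one_{\{u>0\}}\sqrt{m(u)}(\nabla\Delta u+\gamma)$ belongs to $L^2((0,T)\times\T)$ for all $T$.
\item The flux $j=\sqrt{m(u)}\,w$ satisfies $\partial_tu+\dv j=0$ in the sense of distributions on $(0,\infty)\times\T$.
\item There is a non-negative $\df\in L^\infty_{\rm loc}([0,\infty))$, the \emph{energy defect}, such that for every smooth vector field $B=B(t,x)$ and almost every $t$
\begin{equation}\label{eq:EVI}
E[u(t)]+\df(t)+\int_0^t\Bigl(\int\bigl(|w|^2-\gamma\cdot j\bigr)+Y[u](B)\Bigr)\le E[u_0]+\int_0^t\bigl(4\|\nabla B\|_\infty+\tfrac12\|B\|_\infty^2\bigr)\df .
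\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
For $B=0$, \eqref{eq:EVI} is the energy-dissipation inequality. If $\df=0$ on a time interval, we may insert arbitrary multiples of a field supported there, and we obtain Young's law $Y[u]=0$ on that interval. By approximation, \eqref{eq:EVI} holds on $[0,T]$ for all $B\in C([0,T];W^{2,4})$.
\end{remark}

By Theorem \ref{thm:mod}(iv) we can fix a sequence $\sigma\to0$ such that $u^\sigma\to u$ in $C([0,T];L^r)$ for all $T,r<\infty$. Then $u^\sigma(t)\rightharpoonup u(t)$ in $H^1$ for every $t$.

In the next three statements we work at one time $t$ at which Theorem \ref{thm:mod}(ii) holds for all members of the sequence. We suppose that
\begin{equation}\label{eq:K}
\|w^\sigma(t)\|_2\le K\quad\text{along a subsequence,}
\end{equation}
and restrict attention to this subsequence. Constants may depend on $t$ and $K$. Put
\[
\mu^\sigma=\bigl(1+(p^\sigma_-)^2\bigr)|\nabla u^\sigma|^2 .
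\]

\begin{lemma}[One-sided pressure estimate]\label{lem:onesided}
We have $\int\mu^\sigma\le C$.
\end{lemma}

\begin{proof}
We omit the superscript and multiply $p=-\Delta u+G_\sigma'(u)$ by $up_-^2$. This is admissible because $u\in W^{2,4}\subset C^1$ and $p\in H^1$. Since $uG_\sigma'(u)\ge-\sigma^2$, we find
\[
0\ge-\int up_-^3\ge\int p_-^2|\nabla u|^2-2\int up_-\nabla p\cdot\nabla u-\sigma^2\int p_-^2 .
\]
Hence $\int p_-^2|\nabla u|^2\le4\|u\nabla p\|_2^2+2\sigma^2\|p\|_2^2$. As $m_\sigma(u)\ge u^2+\sigma^2$, assumption \eqref{eq:K} bounds $\|u\nabla p\|_2$ and $\sigma\|\nabla p\|_2$. By \eqref{eq:pH1} it also bounds $\sigma\|p\|_2$.
\end{proof}

The term $W_\sigma'(u^\sigma)$ in the pressure is not bounded. We remove it by a substitution with a one-dimensional profile, as is customary in singular perturbation problems, and then use the Aleksandrov--Bakelman--Pucci argument \cite[Section 9.1]{GT}. For $\lambda\in(0,1]$ let
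\[
Z_\lambda^\sigma(y)=\int_0^y\bigl(\lambda^2+2W_\sigma\bigr)^{-1/2},\qquad U=Z^\sigma_\lambda(u^\sigma).
\]

\begin{lemma}\label{lem:ABP}
Let $\varphi$ be a harmonic polynomial, let $k>0$, and suppose that
\[
\min_{\partial\BB_\rho}(U-\varphi)-\min_{\overline\BB_\rho}(U-\varphi)\ge2\rho k .
\]
Let $\Xi\subset\{|\xi|<k\}$ be a Borel set such that $|\xi+\nabla\varphi|\ge1$ in $\BB_\rho$ for all $\xi\in\Xi$. Then $\lambda^4|\Xi|\le\int_{\BB_\rho}\mu^\sigma$. In particular, on every disc,
\begin{equation}\label{eq:minprinciple}
\min_{\overline\BB_\rho}u^\sigma\ge\min_{\partial\BB_\rho}u^\sigma-C\rho .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta U=(Z_\lambda^\sigma)'(u^\sigma)\bigl(\Delta u^\sigma-W_\sigma'(u^\sigma)|\nabla U|^2\bigr)$ and $\Delta u^\sigma\le p_-^\sigma+1+W_\sigma'(u^\sigma)$. Since $W_\sigma'(u^\sigma)\ge0$, it follows that
\[
\Delta U\le\lambda^{-1}(1+p_-^\sigma)\quad\text{and}\quad|\nabla u^\sigma|\ge\lambda\qquad\text{a.e. in }\{|\nabla U|\ge1\}.
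\]
For each $\xi\in\Xi$, the function $U-\varphi-\xi\cdot x$ attains its minimum over $\overline\BB_\rho$ in the interior. The map $\nabla(U-\varphi)\in W^{1,4}$ sends the set of these minimum points onto $\Xi$. At almost every such point we have $|\nabla U|\ge1$ and $\nabla^2(U-\varphi)\ge0$, and therefore
\[
0\le\det\nabla^2(U-\varphi)\le\tfrac14(\Delta U)^2\le\lambda^{-4}\mu^\sigma .
\]
The area formula, which holds for planar maps of class $W^{1,4}$, proves the first claim.

Now take $\lambda=1$, $\varphi=0$ and $\Xi=\{1\le|\xi|<k\}$. Lemma \ref{lem:onesided} gives $k\le C$, and \eqref{eq:minprinciple} follows because $(Z_1^\sigma)'\ge2^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop:slice}
Under assumption \eqref{eq:K}, the function $u=u(t)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is continuous and belongs to $H^3_{\rm loc}(\{u>0\})$.
\item $\one_{\{u>0\}}w^\sigma\rightharpoonup w:=\one_{\{u>0\}}\sqrt{m(u)}(\nabla\Delta u+\gamma)$ in $L^2(\T)$.
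\item There are at most countably many zeros $x_0$ of $u$ at which
\begin{equation}\label{eq:steep}
u(x)\ge\theta\bigl((x-x_0)\cdot\nu\bigr)_+-o(|x-x_0|)\qquad\text{for some }\theta>1\text{ and some unit vector }\nu .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following fact about circles. Given a centre and a subsequence, for almost every radius there is a further subsequence along which $u^\sigma\to u$ uniformly on the circle. Indeed, we may assume convergence in $L^2$ on almost every circle, and Fatou's lemma provides a subsequence that is bounded in $H^1$ of the circle.

Let $\eps(\rho)=\rho+\sup_x\|\nabla u\|_{L^2(\BB_\rho(x))}$. This function is increasing and tends to zero with $\rho$. Let $u_{x,\rho}$ be the mean of $u$ over $\BB_\rho(x)$.

\step{Step 1: Discs with large mean.}
By the Poincar\'e inequality and the Sobolev inequality on circles, we have $|u-u_{x,\rho}|\le C\eps(\rho)$ on $\partial\BB_{\rho'}(x)$ for a set of radii $\rho'\in(\rho/2,\rho)$ of positive measure. By \eqref{eq:minprinciple}, every subsequence thus has a further subsequence with
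\[
u^\sigma\ge u_{x,\rho}-C_1\eps(\rho)\quad\text{in }\BB_{\rho/2}(x).
\]
Suppose that $u_{x,\rho}\ge2C_1\eps(\rho)$. Then $u^\sigma\ge C_1\eps(\rho)$ in $\BB_{\rho/2}(x)$, so that $\|\nabla p^\sigma\|_{L^2(\BB_{\rho/2}(x))}\le C/\eps(\rho)$. Moreover $G_\sigma''(u^\sigma)\to0$ uniformly in this disc. Hence
\begin{equation}\label{eq:localflux}
\nabla p^\sigma\rightharpoonup-\nabla\Delta u\quad\text{in }L^2(\BB_{\rho/2}(x)).
\end{equation}
Interior estimates for the Laplacian, applied to $\nabla u$, give $u\in H^3(\BB_{\rho/4}(x))$ and
\[
\rho\|\nabla u\|_{L^\infty(\BB_{\rho/4}(x))}\le C\bigl(\eps(\rho)+\rho^2/\eps(\rho)\bigr)\le C\eps(\rho).
\]
Consequently $|u-u_{x,\rho}|\le C_2\eps(\rho)$ in $\BB_{\rho/4}(x)$.

\step{Step 2: Discs with small mean.}
Suppose that $u_{x,\rho}<2C_1\eps(\rho)$, and let $y\in\BB_{\rho/4}(x)$ be a Lebesgue point with $u(y)>8C_1\eps(\rho)$. Since $u_{y,\rho/2}<8C_1\eps(\rho)$, there is $\rho'<\rho/2$ with $u_{y,\rho'}=8C_1\eps(\rho)\ge2C_1\eps(\rho')$. Step 1 gives $u(y)\le(8C_1+C_2)\eps(\rho)$.

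In both cases the oscillation of $u$ on $\BB_{\rho/4}(x)$ is at most $C\eps(\rho)$, so $u$ is continuous. If $u(x)>0$, then Step 1 applies for small $\rho$. This proves (i). By \eqref{eq:localflux}, every weak accumulation point of $w^\sigma$ agrees with $w$ near $x$, which proves (ii).

\step{Step 3: The contact angle.}
Passing to a subsequence, we may assume that $\mu^\sigma\dd x$ converges weakly to a finite measure $\mu$. We show that every zero satisfying \eqref{eq:steep} is an atom of $\mu$. Choose coordinates with $x_0=0$ and $\nu=(1,0)$. Choose $\lambda\in(0,1]$ and $\delta>0$ with $\theta(1+\lambda^2)^{-1/2}=1+8\delta$, and let
\[
\varphi=(1+4\delta)x_1+\delta(x_1^2-x_2^2)/\rho .
\]
Then $|\nabla\varphi|\ge1+2\delta$ in $\BB_\rho$, and $(1+8\delta)(x_1)_+-\varphi\ge\delta\rho$ on $\partial\BB_\rho$. Note that $Z^\sigma_\lambda(y)\to y(1+\lambda^2)^{-1/2}$ locally uniformly. For almost every small $\rho$ we therefore have $U-\varphi\ge\frac34\delta\rho$ on $\partial\BB_\rho$ along a subsequence. On the other hand, $\limsup_\sigma\min_{\overline\BB_\rho}(U-\varphi)\le0$, because $u^\sigma\to u$ in $L^2$ and $u$ is continuous with $u(0)=0$. Lemma \ref{lem:ABP} with $k=\delta/4$ and $\Xi=\{|\xi|<k\}$ gives $\mu(\overline\BB_\rho)\ge\pi\lambda^4k^2$. Letting $\rho\to0$ proves (iii).
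\end{proof}

\begin{theorem}[Existence]\label{thm:existence}
For every non-negative $u_0\in H^1(\T)$, the limit $u$ is a weak solution to \eqref{eq:PDE} in the sense of Definition \ref{def:weak}. For almost every $t$, the function $u(t)$ has at most countably many zeros at which \eqref{eq:steep} holds.
\end{theorem}

\begin{proof}
\step{(i) Identification of the flux.}
By Fatou's lemma, $\liminf_\sigma\|w^\sigma(t)\|_2^2$ is locally integrable. Thus Proposition \ref{prop:slice} applies at almost every time. This gives the last assertion and (W1). Here $w$ is jointly measurable, since on $\{u>0\}$ the field $\nabla\Delta u$ is almost everywhere the limit of the corresponding derivatives of spatial mollifications of $u$.

Let $\phi$ be a bounded vector field and put $I_\sigma(t)=\int(\one_{\{u>0\}}w^\sigma-w)\cdot\phi$. For each $K$, Proposition \ref{prop:slice}(ii) shows that $I_\sigma(t)\one_{\{\|w^\sigma(t)\|_2\le K\}}\to0$ for almost every $t$. The functions $I_\sigma$ are bounded in $L^2(0,T)$, and the times with $\|w^\sigma(t)\|_2>K$ have measure at most $C/K^2$. Hence $I_\sigma\to0$ in $L^1(0,T)$, and so
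\begin{equation}\label{eq:wconv}
\one_{\{u>0\}}w^\sigma\rightharpoonup w\quad\text{in }L^2((0,T)\times\T).
\end{equation}
Since $\sqrt{m_\sigma(u^\sigma)}\to\sqrt{m(u)}$ in $L^2$, and this limit vanishes on $\{u=0\}$, we obtain $j^\sigma\rightharpoonup j$ in $L^1$. This proves (W2).

\step{(ii) The energy defect.}
Multiplying the equation for $p^\sigma$ by $-\dv(u^\sigma B)$ gives, at almost every time,
\begin{equation}\label{eq:stress}
\delta E^\sigma(B)+\int\Bigl(\frac{u^\sigma}{\sqrt{m_\sigma(u^\sigma)}}\,w^\sigma-u^\sigma\gamma\Bigr)\cdot B=0,
\end{equation}
where
\[
\delta E^\sigma(B)=\int\tfrac12\nabla u^\sigma\cdot M\nabla u^\sigma+q\bigl(G_\sigma(u^\sigma)-u^\sigma G_\sigma'(u^\sigma)\bigr)-u^\sigma\nabla u^\sigma\cdot\nabla q .
\]
Define
\[
\df_\sigma(t)=\tfrac12\|\nabla(u^\sigma-u)\|_2^2+\int_{\{u=0\}}W_\sigma(u^\sigma)+\sigma^2\int S(u^\sigma).
\]
Along a subsequence, $\df_\sigma$ converges weakly-$*$ in $L^\infty_{\rm loc}$ to some $\df\ge0$. On $\{u(t)>0\}$ we have $W_\sigma(u^\sigma)\to\frac12$ and $u^\sigma W_\sigma'(u^\sigma)\to0$ in measure. Furthermore $|W_\sigma-yW_\sigma'|\le W_\sigma$ by \eqref{eq:W}, $yS'(y)=y-1$, and $|q|,|M|\le4|\nabla B|$. It follows that
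\[
E^\sigma[u^\sigma]=E[u]+\df_\sigma+o(1),\qquad|\delta E^\sigma(B)-\delta E[u](B)|\le4\|\nabla B\|_\infty\df_\sigma+o(1),
\]
where the terms $o(1)$ are locally bounded in $t$, uniformly in $\sigma$, and tend to zero for every $t$.

\step{(iii) Young's law.}
Add the time integral of \eqref{eq:stress} to the inequality in Theorem \ref{thm:mod}(iii). On $\{u=0\}$ we use \eqref{eq:W} in the form
\[
|w^\sigma|^2+\frac{u^\sigma}{\sqrt{m_\sigma(u^\sigma)}}\,w^\sigma\cdot B\ge-\tfrac12|B|^2W_\sigma(u^\sigma).
\]
On $\{u>0\}$ we use \eqref{eq:wconv}, lower semicontinuity, and the convergence $u^\sigma/\sqrt{m_\sigma(u^\sigma)}\to u/\sqrt{m(u)}$ in $L^2$. Multiplying by a non-negative test function of $t$, integrating and letting $\sigma\to0$ gives \eqref{eq:EVI}.
\end{proof}

\section{Weak--strong uniqueness}\label{sec:ws}

Let $(\Omega_t)_{t\in[0,T]}$ be a smooth family of open subsets of $\T$ with smooth boundaries $\Gamma_t$. We write $\Omega$ and $\Gamma$ for the corresponding subsets of space-time. Let $s$ be the signed distance to $\Gamma_t$, positive in $\Omega_t$, and let $\partial_s=\nabla s\cdot\nabla$.

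A smooth function $f$ on a thin collar $\{0<s<s_0\}$ is said to be of class $\cO^k$ if
\[
|X_1\cdots X_Nf|\le Cs^{k-\delta}
\]
for all $\delta>0$, $N\ge0$ and all smooth space-time vector fields $X_i$ tangent to $\Gamma$, with $C$ depending on these choices. For example, $s^k\log^l s\in\cO^k$. Products satisfy $\cO^k\cO^l\subset\cO^{k+l}$, every derivative maps $\cO^k$ into $\cO^{k-1}$, and for $k\ge0$ integration from $\Gamma$ along normals maps $\cO^k$ into $\cO^{k+1}$. Functions of class $\cO^0$ lie in $L^r$ for every $r<\infty$, uniformly in time.

\begin{definition}\label{def:classical}
A function $v$ is a \emph{classical solution} on $[0,T]$ if it is smooth and positive in $\Omega$, vanishes outside $\Omega$, solves the first line of \eqref{eq:PDE} in $\Omega$, and satisfies
\begin{equation}\label{eq:expansion}
v=s+as^2\log s+bs^2+\cO^3
\end{equation}
with smooth functions $a$, $b$ that are constant along normals.
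\end{definition}

We shall see that $2a=-\partial_ts$, which is the kinematic condition in \eqref{eq:PDE}. In particular, the logarithm in \eqref{eq:expansion} is present wherever the contact line moves.

We extend $v|_\Omega$ to a function $z$ on $[0,T]\times\T$. For small $s\le0$ we set $z=s+(b+\frac32a)s^2$, and we continue this smoothly by negative values. Then $v=z_+$, and $|z|$ is comparable to the distance from $\Gamma_t$. For a non-negative $u\in H^1$ we put $\chi=\one_{\{u>0\}}$, $\chi_v=\one_{\{v>0\}}$ and
\[
e=\nabla u-\chi\nabla z,\qquad \Sigma=|\chi-\chi_v||z|,\qquad F=(u-z)^2-z_-^2=(u-v)^2+2z_-u .
\]
We measure the deviation of $u$ from $v$ by
\[
\cD=\int|e|^2+\Sigma+F\ \ge\ \|u-v\|_2^2 ,
\]
which vanishes if and only if $u=v$.

\begin{theorem}[Weak--strong uniqueness]\label{thm:ws}
Let $v$ be a classical solution on $[0,T]$, and let $u$ be any weak solution, with energy defect $\df$. Then
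\[
\cD(t)+\df(t)\le C\,\cD(0)^{\exp(-Ct)}\qquad\text{for almost every }t\in(0,T),
\]
where $C$ depends only on $v$, $\kappa$, $\gamma$, $L$, $T$ and a bound for $\|u\|_{L^\infty(0,T;H^1)}$. In particular, if $u_0=v(0)$, then $u=v$ on $[0,T]$ and $\df=0$ almost everywhere in $(0,T)$.
\end{theorem}

\begin{corollary}\label{cor:conv}
If $u_0=v(0)$, then the solutions $u^\sigma$ of Theorem \ref{thm:mod} converge to $v$ in $C([0,T];L^2)$ and in $L^2(0,T;H^1)$ as $\sigma\to0$.
\end{corollary}

\begin{proof}
Every accumulation point equals $v$ and has defect zero, so that $\int_0^T\df_\sigma\to0$.
\end{proof}

For the rest of the section, constants have the dependence stated in Theorem \ref{thm:ws}. We write $\ell=1+|\log|z||$ and
\[
\eta(y)=y\log y-(1+y)\log(1+y)\quad\text{for }y>0,\qquad\eta(y)=\eta'(y)=0\quad\text{for }y\le0 .
\]
On $[0,\infty)$ the function $\eta$ is convex and decreasing. For $y>0$ we have
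\begin{equation}\label{eq:eta}
\eta''(y)=\frac1{y(1+y)},\qquad y\eta'(y)-\eta(y)=\log(1+y),\qquad|\eta(y)|\le y\bigl(1+\log(1+1/y)\bigr).
\end{equation}

\subsection{Fields associated with the classical solution}

The velocity of the liquid is in general not Lipschitz continuous, since its tangential part contains a term $s\log s$. We move this part into a divergence-free flux. Let $k(y)=y^2/(1+y)$.

\begin{lemma}\label{lem:fields}
There are a smooth function $A$ supported in $\{|\nabla z|\ge\frac12\}$, a vector field $B$ and a function $\psi$ vanishing outside $\Omega$ with the following properties. Here $r<\infty$ is arbitrary and $D_t=\partial_t+B\cdot\nabla$.
\begin{enumerate}[label=(\roman*)]
\item We have $z\in C^1$ and $|\nabla^2z|\le C\ell$. The function $P=\frac12(1-|\nabla z|^2)+A\eta(z)$ satisfies $|P|\le C|z|$.
\item The functions $g_0=-\Delta z+A\eta'(z)$ and $\psi$ are continuous, and $\partial_tg_0,\nabla g_0,\nabla\psi\in L^\infty(0,T;L^r)$.
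\item We have $B\in C([0,T];W^{2,r})$, $|\nabla^2B|\le C\ell$ and, off $\Gamma$, $z\nabla^3B\in L^\infty(0,T;L^r)$. The field $B$ is smooth on the closed set $\{z\le0\}$, and $B=A\nabla z$ on $\Gamma$.
\item In $\Omega$ we have $m(v)(\nabla\Delta v+\gamma)=vB+\nabla^\perp(\psi k(v))$, and hence $D_tz=-qz$.
\item We have $|q-\nabla z\cdot M\nabla z|\le C\ell|z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta(s)$ be a cut-off function which equals one near $\Gamma$ and has thin support, and let $A=2a\zeta(s)$. For $s>0$ we have $|\nabla z|^2=1+4as\log s+O(s)$ and $\eta(z)=s\log s+O(s)$. This gives (i). Moreover,
\[
\Delta v=2a\log s+\Delta s+3a+2b+\cO^1,\qquad\eta'(v)=\log s+\cO^1 .
\]
Thus $g_0=-\Delta s-3a-2b+\cO^1$ for $s>0$. By our choice of $z$, this matches the boundary value of $-\Delta z$ from outside, and (ii) holds for $g_0$.

The flux of $v$ is $j_v=2as\nabla s+\cO^2$. In $\Omega$ define
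\[
\Psi=\zeta(s)\int_0^sj_v\cdot\nabla^\perp s\in\cO^3,\qquad\psi=\frac{\Psi}{k(v)}\in\cO^1,\qquad B=\frac{j_v-\nabla^\perp\Psi}{v},
\]
where the integral is taken along normals. This gives (iv) and the rest of (ii). Near $\Gamma$ we have $B=\beta\nabla s$, and $\beta\to2a$ as $s\to0$.

Let $\mathcal J$ be the Jacobian of normal coordinates. The function $\partial_ts$ is constant along normals, and the field $\partial_t-(\partial_ts)\partial_s$ annihilates $s$. Hence $\mathring v=\partial_tv-\partial_ts\,\partial_sv$ is a combination of $s^2$ and $s^2\log s$ with smooth coefficients, up to $\cO^3$. Integrating the equation $\partial_s(\mathcal Jv\beta)=-\mathcal J\partial_tv$, we obtain
\[
\beta=-\partial_ts+\frac1{\mathcal Jv}\int_0^s\bigl(v\,\partial_ts\,\partial_s\mathcal J-\mathcal J\mathring v\bigr)=-\partial_ts+c_1s+c_2s^2+c_3s^2\log s+\cO^3
\]
with smooth $c_i$. In particular $2a=-\partial_ts$. Setting $B=\zeta(s)(-\partial_ts+c_1s)\nabla s$ for $s\le0$ gives (iii).

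Finally, (iv) implies that in $\Omega$
\begin{equation}\label{eq:Dtgrad}
D_t|\nabla z|^2=-2q|\nabla z|^2-2z\nabla q\cdot\nabla z-2\nabla z\cdot\nabla B\,\nabla z .
\end{equation}
Near $\Gamma$, $D_t$ is a combination of tangent fields with bounded coefficients, and $|\nabla z|^2-1\in\cO^1$. So the left-hand side tends to zero at $\Gamma$. Therefore $q-\nabla z\cdot M\nabla z=q(1+|\nabla z|^2)+2\nabla z\cdot\nabla B\,\nabla z$ vanishes on $\Gamma$. Its gradient is bounded by $C\ell$, and (v) follows.
\end{proof}

\subsection{The relative energy}

In this subsection time is fixed. Note that $\cD\le C$ and that $e=0$ almost everywhere in $\{u=0\}$. Let $\omega(y)=y\log(\mathrm e+1/y)$.

\begin{lemma}\label{lem:F}
We have $\|\nabla F\|_1+\|F\|_2\le C\cD$ and
\begin{equation}\label{eq:log}
\int\ell\,(\Sigma+|\nabla F|)+\int_{\{z<0\}}u\le C\omega(\cD).
\end{equation}
\end{lemma}

\begin{proof}
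A direct computation gives
\begin{equation}\label{eq:gradF}
\nabla F=2(u-z)e+2\Sigma\nabla z,\qquad\chi(u-z)^2\le F+|z|\Sigma .
\end{equation}
Thus $\|F\|_{W^{1,1}}\le C\cD$, which proves the first claim.

Let $\rho\le\frac12$. The integrands in \eqref{eq:log} are bounded in $L^{3/2}$, so the set $\{|z|<\rho\}$ contributes at most $C\rho^{1/3}$. On its complement we have $\ell\le C\log(1/\rho)$ and $u\one_{\{z<0\}}\le F/|z|$. The trace theorem on the curves parallel to $\Gamma_t$ gives $\int_{\{|z|\ge\rho\}}F/|z|\le C\log(1/\rho)\|F\|_{W^{1,1}}$. Choose $\rho=\min\{\cD^3,\frac12\}$.
\end{proof}

The next lemma contains the cancellation of logarithms. Put
\[
N=\eta(u)-\eta(z)-\eta'(z)(u-z)=\eta(u)-\eta(v)-\eta'(z)(u-v).
\]

\begin{lemma}\label{lem:N}
We have
\begin{equation}\label{eq:etadiff}
|\eta(u)-\eta(v)|\le C\ell\sqrt F .
\end{equation}
If $\alpha$ is Lipschitz continuous and supported in $\{|\nabla z|\ge\frac12\}$, then for every $\delta>0$
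\[
\Bigl|\int\alpha\bigl(N-(\chi-\chi_v)\eta(z)\bigr)\Bigr|\le\delta\cD+C_\delta\int F ,
\]
where $C_\delta$ also depends on $\|\alpha\|_{W^{1,\infty}}$.
\end{lemma}

\begin{proof}
If $z>0$, convexity bounds the modulus of the difference quotient of $\eta$ between $u$ and $z$ by $|\eta(z)|/z\le C\ell$. If $z<0$ and $u\ge|z|$, then $|\eta(u)|\le C\ell u$. If $z<0$ and $0<u<|z|$, then
\[
|\eta(u)|\le u\bigl(C\ell+\log(|z|/u)\bigr)\le C\ell\sqrt{u|z|}.
\]
This proves \eqref{eq:etadiff}.

Let $Z=\int_z^u(\eta(y)-\eta(z))\dd y$. The lower limit may be replaced by $v$, and $\eta$ is monotone, so $|Z|\le C\ell F$. Since $\eta(z)\in W^{1,r}$ for all $r<\infty$, we have $Z\in W^{1,1}$ with
\[
\nabla Z=(\eta(u)-\eta(z))\nabla u-\eta'(z)(u-z)\nabla z=(\eta(u)-\eta(v))\,e+\bigl(N-(\chi-\chi_v)\eta(z)\bigr)\nabla z .
\]
We multiply by $\alpha\nabla z/|\nabla z|^2$, whose divergence is bounded by $C\ell$, and integrate by parts. The integral in question is then bounded by $C\int(\ell^2F+\ell\sqrt F|e|)$. Finally,
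\[
\int\ell^2F\le C\|F\|_{4/3}\le C\|F\|_1^{1/2}\|F\|_2^{1/2}\le C\|F\|_1^{1/2}\cD^{1/2},
\]
and the claim follows from Young's inequality.
\end{proof}

Let $\Theta(y)=\int_0^y\arctan$. With a constant $\Lambda>0$ to be chosen, define
\[
\cG(t,x,y)=g_0y-A\eta(y)-\Lambda\bigl(\Theta(y-z)-\Theta(z_-)\bigr),\qquad g=\partial_y\cG ,
\]
and
\[
\cR[f]=E[f]-\int\cG(t,x,f),\qquad\cE=\cR[u]-\cR[v].
\]
Observe that $g(t,x,v)=-\Delta v$ in $\Omega$. We shall use twice that, for a symmetric matrix $H$,
\begin{equation}\label{eq:quadratic}
\tfrac12\nabla u\cdot H\nabla u-\tfrac12\nabla v\cdot H\nabla v=\tfrac12e\cdot He+\nabla z\cdot H\nabla(u-v)-\tfrac12(\chi-\chi_v)\nabla z\cdot H\nabla z .
\end{equation}

\begin{proposition}[Coercivity]\label{prop:coercive}
If $\Lambda$ is large enough, then $c\,\cD\le\cE\le C\cD$ with $c>0$.
\end{proposition}

\begin{proof}
Let $\tilde F=\Theta(u-z)-\Theta(z_-)$. By \eqref{eq:quadratic} and the definition of $g_0$, the terms linear in $u-v$ cancel, and
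\[
\cE=Q+\int A\bigl(N-(\chi-\chi_v)\eta(z)\bigr)+\Lambda\int\tilde F,\qquad Q=\int\tfrac12|e|^2+(\chi-\chi_v)P .
\]
Since $y/(1+y)\le\arctan y\le y$ for $y\ge0$, we have $F/(1+|u-z|)\le2\tilde F\le F$. The upper bound now follows from Lemmas \ref{lem:fields}(i) and \ref{lem:N}.

\step{(i) Away from the contact line.}
Let $\rho$ be small. In $\{z<0\}$ we have
\[
\tfrac12|e|^2+\chi P+\nabla z\cdot\nabla u=\tfrac12|\nabla u|^2+\tfrac12\chi\ge c_1(|e|^2+\Sigma)
\]
with some $c_1\in(0,\frac12]$. Let $0\le\zeta_0\le1$ be a smooth function of $z$ which equals one for $z\le-2\rho$ and zero for $z\ge-\rho$. We add $\int\dv(u\zeta_0\nabla z)=0$ to $Q$. We have $u\le F/\rho$ in $\{z\le-\rho\}$, $\Sigma\le F/\rho$ in $\{z\ge\rho\}$, and $|(\chi-\chi_v)P|\le C\Sigma$ everywhere. Hence
\[
Q\ge c_1\int(|e|^2+\Sigma)-C\int_{\{|z|<2\rho\}}\Sigma-C_\rho\int F ,
\]
where $c_1$ and $C$ do not depend on $\rho$.

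\step{(ii) Near the contact line.}
Let $0\le\zeta_1\le1$ be a smooth function of $z$ which equals one for $|z|\le2\rho$ and zero for $|z|\ge3\rho$. On its support $\nabla s\cdot\nabla z\ge\frac12$. Multiplying \eqref{eq:gradF} by $\zeta_1\nabla s$ and integrating by parts gives
\[
\int_{\{|z|<2\rho\}}\Sigma\le C_\rho\int F+2\int\bigl(\sqrt F+\sqrt{3\rho\Sigma}\bigr)|e|\le C\sqrt\rho\,\cD+C_\rho\int F .
\]
For a suitable $\rho$ we obtain $Q\ge\frac12c_1\cD-C\int F$. By Lemma \ref{lem:N},
\[
\cE\ge\tfrac14c_1\cD-C\int F+\Lambda\int\tilde F .
\]

\step{(iii) Choice of $\Lambda$.}
Distinguishing the cases $F\ge1/\delta$ and $F<1/\delta$, we see that $F\le\delta F^2+C_\delta\tilde F$. By Lemma \ref{lem:F}, $\int F^2\le C\cD^2\le C\cD$. It remains to take first $\delta$ small and then $\Lambda$ large.
\end{proof}

\subsection{Evolution of the relative energy}

From now on $\Lambda$ is fixed. We compare the flux $j$ of the weak solution with
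\[
J=uB+\nabla^\perp(\psi k(u)).
\]
Since $\dv J=\dv(uB)$, this flux transports $u$ by $B$. The corresponding rate of change of $\cR$ is
\[
\cT[f]=\delta E[f](B)-\int\bigl(D_t\cG+q(\cG-yg)\bigr)\big|_{y=f},
\]
where $D_t$ acts on $\cG$ at fixed $y$.

\begin{lemma}\label{lem:transport}
We have $|\cT[u]-\cT[v]|\le C\omega(\cD)$.
\end{lemma}

\begin{proof}
The terms containing $\Lambda$ vanish in $\cT[v]$. In $\cT[u]$ they are $\Lambda$ times the integral of
\[
q\bigl(\tilde F-u\arctan(u-z)\bigr)-\bigl(\arctan(u-z)-\arctan z_-\bigr)D_tz .
\]
In $\Omega$ this equals $q(\tilde F-(u-z)\arctan(u-z))$. Outside $\Omega$ we have $|D_tz|\le C|z|$, because $D_tz$ is smooth there and vanishes on $\Gamma$. In both cases the expression is bounded by $CF$.

Let $\alpha=D_tA$. By \eqref{eq:eta}, the remaining part of $\cT[f]$ is
\[
\delta E[f](B)+\int\alpha\eta(f)-qA\log(1+f)-fD_tg_0 .
\]
We use \eqref{eq:quadratic} with $H=M$, the identity $u^2-v^2=F+2z(u-v)$, and Taylor's formula for $\log(1+y)$. As $M\nabla z$ and $z\nabla q$ belong to $W^{1,r}$, we may integrate by parts and obtain
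\[
\cT[u]-\cT[v]=\int\tfrac12e\cdot Me+\tfrac12(\chi-\chi_v)(q-\nabla z\cdot M\nabla z)-\tfrac12\nabla q\cdot\nabla F+\alpha N+(u-v)\mathcal L+O(F),
\]
where, off $\Gamma$,
\[
\mathcal L=-\dv(M\nabla z)+z\Delta q+\alpha\eta'(z)-\frac{qA}{1+v}-D_tg_0 .
\]
Outside $\Omega$ the function $\mathcal L$ is bounded. In $\Omega$, the equation $D_tz=-qz$ gives
\begin{align*}
D_tg_0&=\Delta(qz)+\Delta B\cdot\nabla z+2\nabla B:\nabla^2z+\alpha\eta'(z)-\frac{qA}{1+z},\\
-\dv(M\nabla z)&=2\nabla q\cdot\nabla z+q\Delta z+\Delta B\cdot\nabla z+2\nabla B:\nabla^2z ,
\end{align*}
so that $\mathcal L=0$ there. By Lemma \ref{lem:N}, $|\int\alpha N|\le C\cD+C\int\ell\Sigma$. The claim now follows from Lemma \ref{lem:fields}(iii),(v) and \eqref{eq:log}.
\end{proof}

On $\{u>0\}$ we write $\pi=g(t,x,u)$ for the comparison pressure. Thus
\begin{equation}\label{eq:gradpi}
\nabla\pi=\nabla g_0-\eta'(u)\nabla A-A\eta''(u)\nabla u-\frac{\Lambda e}{1+(u-z)^2},\qquad u\nabla\pi\in L^2 .
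\end{equation}

\begin{lemma}\label{lem:flux}
We have $\displaystyle\int_{\{u>0\}}\frac{|J-m(u)(\gamma-\nabla\pi)|^2}{m(u)}\le C\cD$.
\end{lemma}

\begin{proof}
Define
\[
R(y,\xi)=B+\frac{k(y)}y\nabla^\perp\psi+\frac{k'(y)}y\psi\,\xi^\perp+\frac{m(y)}y\bigl(\nabla g_0-\gamma-\eta'(y)\nabla A-A\eta''(y)\xi\bigr),
\]
extended continuously to $y=0$. By \eqref{eq:gradpi} we have $J-m(u)(\gamma-\nabla\pi)=u\bigl(R(u,\nabla u)+O(|e|)\bigr)$.

In $\Omega$, Lemma \ref{lem:fields}(iv) says that $R(v,\nabla z)=0$. Outside $\Omega$ we have $R(v,\nabla z)=B-A\nabla z=O(|z|)$. The functions $k(y)/y$, $k'(y)/y$ and $m(y)\eta''(y)/y$ are bounded and Lipschitz continuous on $[0,\infty)$. Moreover, $m(y)\eta'(y)/y=(1+\kappa y)(\eta(y)+\log(1+y))$. Together with \eqref{eq:etadiff}, this gives on $\{u>0\}$
\[
|R(u,\nabla u)|\le C\bigl(|e|+z_-+f\sqrt F\bigr),\qquad f=(1+u)(\ell+|\nabla g_0|+|\nabla\psi|).
\]
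Now $m(u)\ge u^2$, $\chi z_-^2\le C\Sigma$, and $\int f^2F\le\|f\|_4^2\|F\|_2\le C\cD$ by Lemma \ref{lem:F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ws}]
\step{(i) Chain rule.}
We claim that $t\mapsto\int\cG(t,x,u)$ is absolutely continuous, with
\begin{equation}\label{eq:chain}
\frac{\mathrm d}{\mathrm dt}\int\cG(t,x,u)=\int(\partial_t\cG)(t,x,u)+\int_{\{u>0\}}j\cdot\nabla\pi .
\end{equation}
First replace $\eta(y)$ by $\eta(y+\delta)$. Then $|\partial_yg|\le C_\delta(1+y)^{-2}$ and $|\nabla_xg|\le C_\delta+|\nabla g_0|$. The formula holds for the spatial mollifications $(u_\rho,j_\rho)$, which solve the continuity equation. The Poincar\'e--Sobolev inequality on discs gives $(u^3)_\rho\le C(u_\rho^3+\|\nabla u\|_2^3)$. Therefore
\[
|j_\rho|^2\le(m(u))_\rho\,(|w|^2)_\rho\le C(1+u_\rho)^3(|w|^2)_\rho .
\]
Thus $|\partial_yg\;j_\rho\cdot\nabla u_\rho|\le C_\delta\bigl((|w|^2)_\rho+|\nabla u_\rho|^2\bigr)$, and we can let $\rho\to0$ by Vitali's theorem. We then let $\delta\to0$ by dominated convergence, using $|j|\eta''(u+\delta)\le C|w|$ and $|j||\eta'(u+\delta)|\le C(1+u)|w|$.

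\step{(ii) Divergence-free fluxes do no work.}
Let $p=-\Delta u$ on $\{u>0\}$, so that $\nabla p=\gamma-j/m(u)$. At almost every time, $p-\pi\in H^1_{\rm loc}(\{u>0\})$ and $u\nabla(p-\pi)\in L^2$. Since $u$ is continuous, the function $\psi k((u-\delta)_+)\in H^1$ has compact support in $\{u>0\}$. Its gradient is bounded by $Cu(|\nabla\psi|+|\nabla u|)$. Letting $\delta\to0$, we obtain
\begin{equation}\label{eq:curl}
\int_{\{u>0\}}\nabla^\perp(\psi k(u))\cdot\nabla(p-\pi)=0 .
\end{equation}

\step{(iii) The relative energy inequality.}
Inequality \eqref{eq:EVI} with the field $-B$ reads
\[
E[u(t)]+\df(t)\le E[u_0]+\int_0^t\Bigl(\int_{\{u>0\}}(j-uB)\cdot\nabla p+\delta E[u](B)+C\df\Bigr).
\]
Since $\chi u\nabla\pi=\nabla[(yg-\cG)|_{y=u}]+(\nabla_x\cG)|_{y=u}$, an integration by parts gives
\[
\int_{\{u>0\}}uB\cdot\nabla\pi=\int\bigl(q(\cG-yg)+B\cdot\nabla_x\cG\bigr)\big|_{y=u}.
\]
The set $\Omega_t$ moves with $B$, and $D_tv=-qv$ in it. Reynolds' transport theorem and \eqref{eq:Dtgrad} therefore give $\frac{\mathrm d}{\mathrm dt}\cR[v]=\cT[v]$. Combining these facts with \eqref{eq:chain} and \eqref{eq:curl}, we arrive at
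\[
\cE(t)+\df(t)\le\cE(0)+\int_0^t\Bigl(\int_{\{u>0\}}(j-J)\cdot\nabla(p-\pi)+\cT[u]-\cT[v]+C\df\Bigr)
\]
for almost every $t$.

\step{(iv) Conclusion.}
On $\{u>0\}$, Young's inequality gives
\[
(j-J)\cdot\nabla(p-\pi)=-\frac{|j-J|^2+(j-J)\cdot\bigl(J-m(u)(\gamma-\nabla\pi)\bigr)}{m(u)}\le\frac{|J-m(u)(\gamma-\nabla\pi)|^2}{4m(u)} .
\]
By Proposition \ref{prop:coercive} and Lemmas \ref{lem:transport} and \ref{lem:flux}, the function $\cD+\df$ satisfies
\[
\cD(t)+\df(t)\le C\cD(0)+C\int_0^t\omega(\cD+\df).
\]
It is bounded by $C$, as \eqref{eq:EVI} with $B=0$ shows. Osgood's lemma for the modulus $\omega(y)=y\log(\mathrm e+1/y)$ gives the asserted estimate. If $\cD(0)=0$, then $u(t)=v(t)$ for almost every $t$, and hence for every $t$ by continuity.
\end{proof}

\appendix

\section{Sliding ridges}\label{app}

The following solutions have one advancing and one receding contact line. By Theorem \ref{thm:ws}, each of them is the only weak solution with its initial value, among all weak solutions depending on both space variables.

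\begin{proposition}
Let $L>1$. For every sufficiently small $V\ne0$ there are $\gamma=(\gamma_1,0)$ and a profile $f$, positive exactly on $(0,1)$, such that $v(t,x)=f(x_1-Vt)$, extended periodically, is a classical solution for all times.
\end{proposition}

\begin{proof}
We need to solve
\begin{equation}\label{eq:ODE}
f'''=\frac{V}{f(1+\kappa f)}-\gamma_1,\qquad f(0)=f(1)=0,\qquad f'(0)=-f'(1)=1 .
\end{equation}
Let $f_0=x(1-x)$, and consider the continuous functions $f$ with $|f-f_0|\le f_0/2$, with the metric induced by the norm $\sup|f|/f_0$. Given such an $f$, put
\[
\gamma_1=6V\int_0^1\frac{f_0}{f(1+\kappa f)}\dd x .
\]
Let $\tilde f$ solve $\tilde f'''=V/(f(1+\kappa f))-\gamma_1$ with $\tilde f(0)=\tilde f(1)=0$ and $\tilde f'(0)=1$. The right-hand side is bounded by $C|V|/f_0$, so $\tilde f\in C^1([0,1])$ is well defined and $|\tilde f-f_0|\le C|V|f_0$. By the choice of $\gamma_1$,
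\[
\tilde f'(0)+\tilde f'(1)=\int_0^1f_0\tilde f'''\dd x=0 .
\]
The same bounds show that $f\mapsto\tilde f$ has Lipschitz constant at most $C|V|$. For small $V$ it has a fixed point, which solves \eqref{eq:ODE}.

Near $x=0$ we have $f'''=O(1/x)$, and hence $f=x+O(x^2|\log x|)$, with corresponding bounds for $f'$ and $f''$. Applying $x\partial_x$ repeatedly to \eqref{eq:ODE}, we find by induction that $f-x\in\cO^2$. Then $f'''-V/x\in\cO^0$, and three integrations give \eqref{eq:expansion} with $a=V/2$. The endpoint $x=1$ is treated in the same way.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} E.~Beretta, M.~Bertsch and R.~Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, \emph{Arch. Rational Mech. Anal.} 129 (1995), 175--200.

\bibitem{BF} F.~Bernis and A.~Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J. Differential Equations} 83 (1990), 179--206.

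\bibitem{BGK} M.~Bertsch, L.~Giacomelli and G.~Karali, Thin-film equations with ``partial wetting'' energy: existence of weak solutions, \emph{Phys. D} 209 (2005), 17--27.

\bibitem{DGG} R.~Dal Passo, H.~Garcke and G.~Gr\"un, On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions, \emph{SIAM J. Math. Anal.} 29 (1998), 321--342.

\bibitem{Deg} S.~Degtyarev, Classical solvability of the multidimensional free boundary problem for the thin film equation with quadratic mobility in the case of partial wetting, \emph{Discrete Contin. Dyn. Syst.} 37 (2017), 3625--3699.

\bibitem{ELS} T.~Eiter, R.~Lasarzik and M.~\'Sliwi\'nski, Existence and selection of solutions in the energy-variational framework with applications in fluid dynamics, arXiv:2601.20455.

\bibitem{FH} J.~Fischer and S.~Hensel, Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020), 967--1087.

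\bibitem{deGennes} P.-G.~de Gennes, Wetting: statics and dynamics, \emph{Rev. Modern Phys.} 57 (1985), 827--863.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GJL} P.~Gladbach, J.~Jansen and C.~Lienstromberg, Non-Newtonian thin-film equations: global existence of solutions, gradient-flow structure and guaranteed lift-off, arXiv:2301.10300.

\bibitem{Gruen} G.~Gr\"un, Droplet spreading under weak slippage: existence for the Cauchy problem, \emph{Comm. Partial Differential Equations} 29 (2004), 1697--1744.

\bibitem{John} D.~John, On uniqueness of weak solutions for the thin-film equation, \emph{J. Differential Equations} 259 (2015), 4122--4171.

\bibitem{K11} H.~Kn\"upfer, Well-posedness for the Navier slip thin-film equation in the case of partial wetting, \emph{Comm. Pure Appl. Math.} 64 (2011), 1263--1296.

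\bibitem{K15} H.~Kn\"upfer, Well-posedness for a class of thin-film equations with general mobility in the regime of partial wetting, \emph{Arch. Ration. Mech. Anal.} 218 (2015), 1083--1130.

\bibitem{KL} M.~Kroemer and T.~Laux, A uniqueness and stability principle for surface diffusion, arXiv:2212.12487.

\bibitem{Mellet} A.~Mellet, The thin film equation with non-zero contact angle: a singular perturbation approach, \emph{Comm. Partial Differential Equations} 40 (2015), 1--39.

\bibitem{Otto} F.~Otto, Lubrication approximation with prescribed nonzero contact angle, \emph{Comm. Partial Differential Equations} 23 (1998), 2077--2164.

\bibitem{Roeger} M.~R\"oger, Existence of weak solutions for the Mullins--Sekerka flow, \emph{SIAM J. Math. Anal.} 37 (2005), 291--301.

\bibitem{TC} R.~Taranets and M.~Chugunova, Contact-point behaviour and uniqueness of weak solutions to the thin-film equation, arXiv:2612.00506.

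\end{thebibliography}

\end{document}
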